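# Generic deformation theory of associative submanifolds and all their covers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Akbulut and Salur identified the infinitesimal deformations of an associative submanifold with the kernel of a twisted Dirac operator. We determine the nonlinear deformation theory in generic families of $G_2$-structures with any finite number of parameters, for all closed immersed associatives, including multiple covers. We prove that their Kuranishi maps satisfy an equivariant jet transversality theorem to every order. The $G_2$-structures may be arbitrary, isometric, closed or coclosed. Consequences include generic super-rigidity for unbranched covers, the exact codimensions of the loci where the kernel jumps, and the isolation of every associative throughout a generic family.

## 1. Introduction

Let $M$ be a closed oriented 7-manifold with a $G_2$-structure $\varphi$, and put $\psi=*\varphi$. An *associative* is an immersion $\iota:Y\to M$ of a closed connected oriented 3-manifold with $\iota^*\varphi=\mathrm{vol}$. It is *simple* if the open set
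$$Y^*=\{x:\iota^{-1}(\iota(x))=\{x\}\}$$
is nonempty. Every associative is a finite cover of a simple one (Lemma 1).

### Previous results

The main theorem of Akbulut and Salur [AS, Theorem 6] extends McLean's theorem [Mc] to arbitrary $G_2$-structures. It says that the infinitesimal deformations of $\iota$ form the kernel of a twisted Dirac operator $D$ on the normal bundle $\nu$. It does not say how large this kernel is, or which of its elements integrate. Call $\iota$ *unobstructed* if $\ker D=0$. The strongest genericity results I know are the following.

* Gayet [Ga] proved smoothness of the moduli space near an embedded associative after a generic perturbation of a closed $G_2$-structure.
* Doan and Walpuski [DW1, §2.5] proved that all *simple* associatives of a generic coclosed $G_2$-structure are unobstructed, and that over a generic path they form a 1-manifold. See also Joyce [J2], and Bera [Be, §2.4], who records the bound $\dim\ker D\le1$ for associative submanifolds along generic paths.

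These results exclude multiple covers, which are a main difficulty in the counting proposals of [J2, DW1]. Transversality for multiply covered associatives is named as future work by Doan and Walpuski [DW2]. Their super-rigidity is again named as future work by Morozov and Shelukhin [MS] in November 2026.

### New results

Fix one of the following classes of $G_2$-structures on $M$:

* **(a)** all $G_2$-structures;
* **(b)** those inducing a given metric;
* **(c)** those with $d\varphi=0$ and $[\varphi]$ given;
* **(d)** those with $d\psi=0$ and $[\psi]$ given.

Let $T$ be a compact manifold of dimension $k\ge0$. Let $\mathcal F$ be the space of smooth families $\Phi=(\varphi_t)_{t\in T}$ in the chosen class, with the $C^\infty$ topology. If $T$ has boundary, we fix the family there and consider only interior parameters $t$. The space $\mathcal F$ is separable and completely metrizable. *Generic* means outside a meagre subset of $\mathcal F$.

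A *triple* $(t_0,\iota,\pi)$ consists of a parameter $t_0$, a simple $\varphi_{t_0}$-associative $\iota:Y\to M$, and a connected Galois cover $\pi:\tilde Y\to Y$ with finite group $G$, possibly trivial. Let $R$ be the kernel of $D$ on $\tilde Y$, viewed as an orthogonal representation of $G$. Lyapunov–Schmidt reduction (§2.3) gives *Kuranishi models*
$$\kappa:(T\times R,(t_0,0))\to(R,0),\qquad \partial_a\kappa(t_0,0)=0 .$$
Their zeros $(t,a)$ correspond to the $\varphi_t$-associative graphs near $\iota\circ\pi$. The germ $\kappa$ is $G$-equivariant, and in case (d) it is a gradient in $a$. Our main theorem says that these are the only constraints.

Let $\mathcal J^r(R)$ be the space of equivariant polynomial maps $R\to R$ of degree at most $r$, required to be gradients in case (d). Define
$$j^r\kappa:T\times R^G\to\mathcal J^r(R)$$
near $(t_0,0)$ by sending $(t,a)$ to the Taylor polynomial of $\kappa(t,a+\cdot)$.

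**Theorem A.** *For each $G$, $R$ and $r$, prescribe countably many submanifolds $\Sigma\subset\mathcal J^r(R)$. For generic $\Phi$, every triple has a Kuranishi model $\kappa$ such that, for every $r$, the map $j^r\kappa$ is transverse at $(t_0,0)$ to every prescribed $\Sigma\subset\mathcal J^r(R)$.*

Write $R=\bigoplus V_i^{\oplus m_i}$ with $V_i$ distinct and irreducible, and put $n_i=\dim\mathrm{End}_G(V_i)\in\{1,2,4\}$. Set
$$c(R)=\sum_i n_im_i^2\ \text{ in cases (a)–(c)},\qquad c(R)=\sum_i\Big(m_i+n_i\binom{m_i}{2}\Big)\ \text{ in case (d)}.$$

**Corollary B.** *For generic $\Phi$ the following hold.*

1. **Stratification.** *The moduli space $\mathcal M$ of pairs $(t,[\iota])$ with $\iota$ simple is a $k$-manifold. Near any triple with kernel $R$, the locus in $\mathcal M$ where the kernel on the cover remains isomorphic to $R$ is a submanifold of codimension $c(R)$. In particular, $c(R)\le k$.*

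2. **Super-rigidity.** *If $k=0$, every associative, simple or not, is unobstructed.*

3. **Isolation.** *For every $k$ and every $t$, every $\varphi_t$-associative, simple or not, is isolated among $\varphi_t$-associatives with the same domain, up to reparametrization.*

4. **Wall-crossing.** *Let $k=1$, $R\ne0$ and $s=t-t_0$. Then $R$ is irreducible, and $\mathrm{End}_G(R)=\mathbb R$ in cases (a)–(c).*
   * *If $R$ is trivial, then $\kappa=c_1s+c_2a^2+\cdots$ with $c_1c_2\neq0$, so a pair of associatives is born or dies.*
   * *If $R$ is nontrivial, then $\partial_a\kappa(t,0)=\mu(t)\,\mathrm{id}$ with $\mu'(t_0)\ne0$. If also $\dim R=1$, then $\kappa=a(c_1s+c_2a^2+\cdots)$ with $c_1c_2\ne0$.*
   * *If simple associatives in the family converge smoothly to $(t_0,\iota\circ\pi)$, then $R$ is faithful. For example, $G=\mathbb Z_2\times\mathbb Z_2$ is then impossible.*

5. **Catastrophes.** *In case (d) with $k\le5$ and $G=1$, every obstructed associative has a model $\kappa=\nabla_af$, where $f$ is a versal unfolding, up to additive constants, of a singularity of type $A_2,\dots,A_6$, $D_4,D_5,D_6$ or $E_6$.*

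Section 7 shows that in case (d) every nontrivial irreducible representation does occur stably on a wall.

All covers in this paper are unbranched, since associatives are immersions. We claim nothing about branched or singular associatives, or about perturbations among torsion-free structures.

### Method and credit

The passage from injectivity of a bilinear "Petri map" to linear equivariant transversality is due to Wendl [We]; see also [DW2, MS]. We need multilinear Petri maps of every order. We prove that all of them are injective throughout generic families (Theorem 6), by induction on the order, using the singularity of the Green kernel of $D$.

The idea of obtaining infinite codimension from an operator of infinite rank appears in Henry [He]. Greilhuber and Kepplinger [GK] proved an infinite-codimension theorem for quadratic relations among Laplace eigenfunctions, and our Green kernel argument is in the spirit of their work. For products of Laplace eigenfunctions of a single generic metric, see [FHL].

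## 2. Preliminaries

### 2.1 The equation

Along an associative, choose an oriented orthonormal tangent frame $e_1,e_2,e_3$. For $z\in TY$ and $u\in\nu$, put $\gamma(z)u=z\times u$ and $\gamma_i=\gamma(e_i)$. The $\gamma_i$ are skew, anticommute, and have square $-1$. With $\omega_i=\langle\gamma_i\cdot,\cdot\rangle$,
$$\varphi=e^{123}+\sum e^i\wedge\omega_i,\qquad \psi=\mathrm{vol}_\nu+e^{23}\wedge\omega_1+e^{31}\wedge\omega_2+e^{12}\wedge\omega_3. \tag{1}$$

A *chart* is a local diffeomorphism $e$ from a disc bundle in a rank 4 bundle $N\to Y$ to $M$. A section $v$ of the disc bundle defines an immersion $\iota_v=e\circ v$. There are countably many closed 3-manifolds, and spaces of immersions are second countable. So countably many charts represent all immersions up to reparametrization.

Regard sections $u,w$ of $N$ as fibrewise constant vertical vector fields. Define $F(\psi,v)\in\Gamma(N^*\otimes\Lambda^3T^*Y)$ and $L=\partial_vF$ by
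$$F(\psi,v)(w)=-v^*(i_we^*\psi),\qquad (Lu)(w)=-v^*(i_w\mathcal L_ue^*\psi).$$
Subject to the open condition $\iota_v^*\varphi>0$, the immersion $\iota_v$ is associative exactly when $F(\psi,v)=0$. The map $F$ is linear in $\psi$, and is smooth in $v$ as a map $C^{2,\alpha}\to C^{1,\alpha}$.

At a solution we identify $N$ with $\iota_v^*TM/TY=\nu$. By (1), $L$ becomes the operator of [AS]:
$$\langle Du,w\rangle=\sum_i\langle\gamma_i\nabla_{e_i}u,w\rangle+(\nabla_u\psi)(e_1,e_2,e_3,w).$$
Thus the equation is elliptic, and $D-D^*$ has order zero. If $d\psi=0$, then
$$d(i_ui_we^*\psi)=i_w\mathcal L_ue^*\psi-i_u\mathcal L_we^*\psi ,$$
so $L$ is formally self-adjoint for every $v$.

We use the same letters for the pullbacks to a Galois cover $\tilde Y$. Sections on $Y$ are the invariant sections on $\tilde Y$.

### 2.2 Simple associatives

We use Aronszajn's theorem [Ar]. Let $P$ be a scalar second-order elliptic operator with smooth real coefficients on a connected domain. If a smooth vector-valued function satisfies $|Pv|\le C(|v|+|\nabla v|)$ and vanishes to infinite order at a point, then it vanishes identically. In particular, nonzero elements of $\ker D$ vanish only to finite order.

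**Lemma 1.** *Every associative is a finite cover of a simple one. For a simple associative, $Y^*$ is dense.*

*Proof.* The functional $\mathrm{Vol}-\int\varphi$ is nonnegative and vanishes on associatives. Its first variation gives $\langle H,w\rangle\mathrm{vol}=-\iota^*(i_wd\varphi)$. So the mean curvature $H$ is a smooth function of the tangent plane.

Write $x\sim x'$ if the sheets through $x$ and $x'$ have the same germ in $M$. This relation is closed. Indeed, let $x_n\sim x_n'$ converge to $x,x'$. The two limiting sheets are tangent, so the second is the graph of a function $v$ over the first. This function vanishes near each $x_n$ for large $n$, hence to infinite order at $x$. The mean curvature equation has the form
$$a^{ij}(x,v,\nabla v)\,\partial_i\partial_jv=b(x,v,\nabla v),\qquad b(x,0,0)=0,$$
with scalar $a^{ij}$. Aronszajn's theorem gives $v=0$.

The quotient map $Y\to Y_0=Y/{\sim}$ is open and locally injective, and the relation is closed. Therefore $Y_0$ is a closed manifold, the quotient map is a finite covering, and $\iota$ descends to an associative $\iota_0$.

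The pairs $x\neq x'$ in $Y_0$ with $\iota_0(x)=\iota_0(x')$ form a compact set. Cover it by finitely many products $B\times B'$ of disjoint closed balls on which $\iota_0$ is an embedding. Each closed set $B\cap\iota_0^{-1}(\iota_0(B'))$ has empty interior, because distinct points of $Y_0$ have distinct germs. Hence $Y_0^*$ is dense. If $\iota$ is simple, the covering has degree one. ∎

Being simple is an open condition in the $C^1$ topology.

### 2.3 Kuranishi models

Fix a simple solution $(\psi_0,v_0)$ and a Galois cover. Use the metric and volume form at this solution to identify $N^*\otimes\Lambda^3T^*Y$ with $N$. On $\tilde Y$, put
$$K=\ker D,\qquad K'=\ker D^*,\qquad d=\dim K.$$
Since $D$ is an equivariant compact perturbation of a self-adjoint operator, $K\cong K'$ as representations. Identify both isometrically with $R$, using the same identification in case (d), where $K=K'$.

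Let $Q$ be the Green operator. It inverts $D:K^\perp\to K'^\perp$ and vanishes on $K'$.

For $(\psi,v)$ near $(\psi_0,v_0)$, $u\in K$ and $w\in K'$, there are unique sections
$$\hat u\in u+K^\perp,\quad \hat w\in w+K'^\perp\qquad\text{with}\qquad L\hat u\in K',\quad L^*\hat w\in K. \tag{2}$$
They depend smoothly, in $C^{1,\alpha}$, on $v\in C^{2,\alpha}$ and on parameters in $\psi$. Every element of $\ker L$ is some $\hat u$, and every element of $\ker L^*$ is some $\hat w$. So **if $\dim\ker L=d$, the hats are isomorphisms onto $\ker L$ and $\ker L^*$.** Note that $\ker L^*\subset\Gamma(N)$ is the annihilator of the image of $L$, so it does not depend on the metric used.

For $\psi$ near $\psi_0$ and small $u\in K$, the implicit function theorem gives a unique $v(\psi,u)\in v_0+u+K^\perp$ near $v_0$ such that
$$\kappa(\psi,u):=F(\psi,v(\psi,u))\in K'. \tag{3}$$
The map $\kappa$ is equivariant, and its zeros parametrize the nearby solutions on $\tilde Y$. Differentiation gives $\partial_uv\cdot a=\hat a$ and $\langle\partial_u\kappa\cdot a,w\rangle=\langle L\hat a,\hat w\rangle$. Hence $\ker\partial_u\kappa\cong\ker L$, and $\kappa$ is a gradient in case (d). All derivatives of $\kappa(\psi_t,u)$ in $(t,u)$ depend continuously on the family $\Phi$.

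Now let $(\psi_{t'},v')$ be any nearby invariant solution whose kernel on $\tilde Y$ has dimension $d$. Write $v'=v(\psi_{t'},u')$ with $u'\in K^G$. We call
$$(t,a)\mapsto\kappa(\psi_t,u'+a)$$
a *Kuranishi model* at that solution. Thus one reduction supplies models at all such solutions near $(\psi_0,v_0)$.

## 3. Varying the $G_2$-structure

An infinitesimal variation of $\varphi=\varphi_{t_0}$ is *admissible* if it has the following form:

* in (a) and (b), it is the derivative of $(\exp sB)^*\varphi$ for a skew endomorphism field $B$ of $TM$;
* in (c), $\dot\varphi$ is exact;
* in (d), $\dot\psi$ is exact.

Any $n$ admissible variations integrate to an *extension* $\Phi_b\in\mathcal F$, defined for small $b\in\mathbb R^n$, with $\Phi_0=\Phi$. To construct it, take a cutoff $\tau(t)$ supported in the interior of $T$ and equal to 1 near $t_0$. In the three cases use, respectively,
$$\exp\big(\tau\textstyle\sum b_iB_i\big)^*\varphi_t,\qquad \varphi_t+\tau\sum b_i\dot\varphi_i,\qquad \psi_t+\tau\sum b_i\dot\psi_i .$$

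Let $\iota=\iota_v$ be a simple associative. Call a pair of unit normal vectors $(\xi,\eta)$ *allowed* if $\eta\perp\xi$ in cases (a)–(c), or if $\eta=\xi$ in case (d). An *elementary field of degree $j\geq 0$* is a fibrewise map $\nu\to\nu$ of the form
$$X(y)=\rho\,\langle\xi,y\rangle^j\eta .$$
Here $(\xi,\eta)$ is a smooth allowed pair over a ball $U\subset Y^*$, and $\rho\in C_c^\infty(U)$.

**Lemma 2.** *For every elementary field $X$ of degree $j$ there is an admissible variation such that, for every section $u$ on every cover,*
$$F(\dot\psi,v+\varepsilon u)=\varepsilon^jX(u)+O(\varepsilon^{j+1}).$$
*If $j\ge1$, the variation vanishes at all points of $\iota(Y)$.*

*Proof.* Use normal coordinates $y\in\nu$ over $U$. Since $U\subset Y^*$, a thin tube over $\operatorname{supp}\rho$ misses $\iota(Y\setminus U)$. Multiply the endomorphism field and the primitives below by a cutoff in $y$, supported in this tube and equal to 1 near $y=0$.

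For a 4-form $\theta$ at a point of $U$, let $\Theta(\theta)\in\nu$ be dual to $\theta(e_1,e_2,e_3,\cdot)$. If the Taylor expansion of $\dot\psi$ in $y$ starts with a term $\dot\psi_j(y)$ of degree $j$, then
$$F(\dot\psi,v+\varepsilon u)=\varepsilon^j\Theta(\dot\psi_j(u))+O(\varepsilon^{j+1}).$$
So it suffices to arrange $\Theta(\dot\psi_j(y))=X(y)$. Put $h=\rho\langle\xi,y\rangle^{j+1}/(j+1)$.

*Cases (a), (b).* By (1), the variation generated by $B$ has $\Theta(\dot\psi)=\sum\gamma_i(Be_i)^\perp$. Choose a skew field $B_0$ with $B_0e_1=-\gamma_1\eta$ and $B_0e_2=B_0e_3=0$ along $U$. Take $B=\rho\langle\xi,y\rangle^jB_0$.

*Case (d).* Take $\dot\psi=-d(h\,\mathrm{vol}_U)=\mathrm{vol}_U\wedge dh$.

*Case (c).* The map $z\mapsto\gamma(z)\xi$ is an isometry from $TY$ onto $\xi^\perp\subset\nu$. So we may choose the frame with $\gamma_1\xi=\eta$. The derivative of $\varphi\mapsto\psi$ is [J1, Proposition 10.3.5]
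$$\dot\psi=*\big(\tfrac43\pi_1+\pi_7-\pi_{27}\big)\dot\varphi=-*\dot\varphi+2*\pi_7\dot\varphi+\tfrac73*\pi_1\dot\varphi .$$
Apply this to $\dot\varphi=\xi^\flat\wedge e^{23}$. The first term lies in $e^1\wedge\Lambda^3\nu^*$ and the last is zero, so neither contributes to $\Theta$. We have $\pi_7\dot\varphi=i_V\psi$, where for $w\in\nu$
$$4\langle V,w\rangle=\langle\dot\varphi,i_w\psi\rangle=\langle\xi,\gamma_1w\rangle .$$
Since $*i_V\psi=\varphi\wedge V^\flat$, we obtain $\Theta(\dot\psi)=2V^\perp=-\frac12\gamma_1\xi=-\frac12\eta$. Thus the exact form $\dot\varphi=-2\,d(h\,e^{23})$ works, as its leading term is $-2\rho\langle\xi,y\rangle^j\xi^\flat\wedge e^{23}$. ∎

Let $\mathcal S\subset\mathrm{End}(\nu)$ consist of the trace-free endomorphisms in cases (a)–(c), and of the symmetric ones in case (d). The matrices $\eta\xi^{\mathsf T}$ of allowed pairs span $\mathcal S$. So the elementary fields of degree one span
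$$\mathcal A=C_c^\infty(Y^*,\mathcal S).$$

## 4. Petri conditions of every order

Fix a triple. Let $\mathcal V$ be the compact manifold of all $p=(x,\xi,\eta)$, where $x\in\tilde Y$ and $(\xi,\eta)$ is an allowed pair in $\nu_x$. Put
$$E_j=S^jK\otimes K'\ \text{ in cases (a)–(c)},\qquad E_j=S^{j+1}K\ \text{ in case (d)}.$$
Define a linear map $\varpi_j:E_j\to C^0(\mathcal V)$ by
$$\varpi_j(u_1\cdots u_j\,w)(p)=\langle u_1(x),\xi\rangle\cdots\langle u_j(x),\xi\rangle\,\langle w(x),\eta\rangle. \tag{4}$$
Condition $(P_j)$ says that $\varpi_j$ is injective. Clearly $(P_0)$ always holds.

**Proposition 3.** *Suppose $(P_0),\dots,(P_r)$ hold at a triple, and let $\kappa$ be any Kuranishi model there. Then the derivatives of its $r$-jet under admissible variations span $\mathcal J^r(R)$.*

*Proof.* Use the notation of §2.3, with the given triple at $v'=v(\psi,u')$. Take the variation associated with an elementary field $X$ of degree $j\le r$. Differentiating (3) gives
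$$F(\dot\psi,v(\psi,u))+L\dot v=\dot\kappa(u),\qquad \dot v\in K^\perp,\quad\dot\kappa(u)\in K' .$$
Put $u=u'+\varepsilon a$. By Lemma 2, the first term is $\varepsilon^jX(\hat a)+O(\varepsilon^{j+1})$, with hats taken at $v'$. The map $(\dot v,\dot\kappa)\mapsto L\dot v-\dot\kappa$ is invertible on $K^\perp\oplus K'$, so $\dot v=O(\varepsilon^j)$.

The operator $L$ at $v(\psi,u)$ differs by $O(\varepsilon)$ from the one at $v'$, whose image is annihilated by $\hat w$. Pairing with $\hat w$ therefore yields
$$\langle\dot\kappa(u'+\varepsilon a),w\rangle=\varepsilon^j\int_{\tilde Y}\rho\,\langle\hat a,\xi\rangle^j\langle\hat w,\eta\rangle+O(\varepsilon^{j+1}). \tag{5}$$

Use the hats to identify $K,K'$ with the kernels at $v'$. The homogeneous part of degree $j$ in $\mathcal J^r(R)$ is then dual to $E_j^G$. Suppose $\beta\in E_j^G$ annihilates the leading terms in (5) for all $X$. Then
$$\int_{\tilde Y}\rho\,\varpi_j(\beta)(x,\xi,\eta)=0\qquad\text{for all }\rho,\xi,\eta .$$
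Since $\varpi_j(\beta)$ is $G$-invariant, it vanishes over $Y^*$, and hence everywhere by density. So $\beta=0$ by $(P_j)$.

Thus the variations of degree $j$ do not change the terms of lower degree, and they span the terms of degree $j$. The claim follows by triangularity. ∎

Let $\beta\in E_j$ and $A\in\mathcal A$. Define $\Lambda_\beta(A)\in C^0(\mathcal V)$ by applying the Leibniz rule to (4): replace one factor at a time by
$$u\mapsto QAu,\qquad w\mapsto Q^*A^{\mathsf T}w,$$
and sum. In case (d) these two rules agree. The next proposition is the key step.

**Proposition 4.** *Let $j\ge1$ and assume $(P_{j-1})$. For every nonzero $\beta\in E_j$, the linear map $\Lambda_\beta:\mathcal A\to C^0(\mathcal V)$ has infinite rank.*

*Proof.* **Step 1: evaluation at a point.** Choose a basis $u_1,\dots,u_d$ of $K$ and regard $\beta$ as a polynomial in it. For $p=(x,\xi,\eta)$, the Leibniz rule gives
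$$\Lambda_\beta(A)(p)=\langle(QAU_p)(x),\xi\rangle+\langle(Q^*A^{\mathsf T}W_p)(x),\eta\rangle,$$
where
$$U_p=\sum_i\varpi_{j-1}\Big(\frac{\partial\beta}{\partial u_i}\Big)(p)\;u_i\in K$$
and $W_p\in K'$. In case (d) all factors are counted in $U_p$, and $W_p=0$.

Some $\partial\beta/\partial u_i$ is nonzero. By $(P_{j-1})$, the open set $\{p:U_p\neq0\}$ is nonempty. Its image in $Y$ is open, so it contains infinitely many points of $Y^*$. Fix $p$ with $U_p\ne0$ and $\pi(x)\in Y^*$.

In terms of the Schwartz kernel of $Q$,
$$\Lambda_\beta(A)(p)=\int_{\tilde Y}\langle A,\sigma_p\rangle,\qquad \sigma_p(y)=\big(Q(x,y)^{\mathsf T}\xi\big)U_p(y)^{\mathsf T}+W_p(y)\big(Q(y,x)\eta\big)^{\mathsf T}.$$
Project $\sigma_p$ to $\mathcal S$ and sum over the sheets of $\pi$. This gives an integrable section $\bar\sigma_p$ on $Y$ which represents the functional $A\mapsto\Lambda_\beta(A)(p)$. It is smooth away from $\pi(x)$.

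We will show that $\bar\sigma_p$ is not smooth at $\pi(x)$. Functionals with distinct singular points in $Y^*$ are linearly independent on $\mathcal A$, so this will prove the proposition. Only the sheet through $x$ contributes to the singularity.

**Step 2: the leading singularity.** Use normal coordinates $z$ centred at $x$ and an orthonormal frame of $\nu$. The operator $Q$ is a classical pseudodifferential parametrix of $D$. Its kernel therefore has the same leading term as the fundamental solution of $\sum\gamma_i\partial_i$:
$$Q(z,0),\ \ Q(0,z)^{\mathsf T}\ =\ -\frac{\gamma(z)}{4\pi|z|^3}+o(|z|^{-2}).$$

Let $m$ be the smaller of the vanishing orders of $U_p$ and $W_p$ at $x$. It is finite by unique continuation. Let $U(z)$ and $W(z)$ be their Taylor terms of degree $m$. These are not both zero, and $DU_p=0$ implies $\sum\gamma_i\partial_iU=0$. We have
$$\sigma_p(z)=-\frac{C(z)}{4\pi|z|^3}+o(|z|^{m-2}),\qquad C(z)=(\gamma(z)\xi)\,U(z)^{\mathsf T}+W(z)\,(\gamma(z)\eta)^{\mathsf T}.$$

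Suppose $\bar\sigma_p$ is smooth. By Taylor's theorem, $|z|^{-3}\mathrm{pr}_{\mathcal S}C(z)$ is a homogeneous polynomial of degree $m-2$, or is zero if $m<2$. But under $z\mapsto-z$ it changes by the sign $(-1)^{m+1}$. Hence
$$\mathrm{pr}_{\mathcal S}C=0 .$$

**Step 3: contradiction.** In case (d), the symmetric product of $\gamma(z)\xi$ and $U(z)$ vanishes. Since $\gamma(z)\xi\ne0$ for $z\neq0$, we get $U=0$. As $W=0$ too, this is a contradiction.

In cases (a)–(c), $C(z)$ is a scalar $4\times4$ matrix of rank at most two, so $C(z)=0$. Consequently
$$U=q\,\gamma(z)\eta,\qquad W=-q\,\gamma(z)\xi$$
for a smooth real function $q$ on $\mathbb R^3\setminus\{0\}$, homogeneous of degree $m-1$. The Dirac equation and Euler's identity give
$$0=\Big\langle\sum\gamma_i\partial_iU,\eta\Big\rangle=-(z\cdot\nabla q+3q)=-(m+2)q .$$
So $U=W=0$, again a contradiction. ∎

## 5. Proof of Theorem A

There are countably many pairs consisting of one of our charts and a finite Galois cover. It therefore suffices to treat one pair.

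Let $Z$ be the space of $(\Phi,t,v)$ for which $\iota_v$ is a simple $\varphi_t$-associative, with the $C^\infty$ topology. Let $Z_d\subset Z$ be the locally closed subset where the kernel on $\tilde Y$ has dimension $d$.

Call a point $z$ of a subset $\mathcal B\subset Z$ *persistent* if every neighbourhood of $z$ in $\mathcal B$ projects onto a neighbourhood of its image in $\mathcal F$. The following lemma is a form of Fort's theorem [Fo].

**Lemma 5.** *Let $\mathcal B\subset Z$ be locally closed. For generic $\Phi$, every point of $\mathcal B$ over $\Phi$ is persistent.*

*Proof.* The projection $\mathrm{pr}:Z\to\mathcal F$ is proper on a small closed neighbourhood of each point. Indeed, suppose $\Phi_n$ converges, $t_n$ stays in a compact set, and $v_n$ stays in a small $C^{2,\alpha}$ ball about a solution. By Schauder estimates and the Arzelà–Ascoli theorem, a subsequence converges in $C^\infty$. If the neighbourhood is small, the limit is again a simple associative.

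The space $\mathcal B$ is locally closed and second countable. So there are countably many sets $C_n\subset\mathcal B$, with $\mathrm{pr}(C_n)$ closed, which include a neighbourhood basis at each point. The boundary of a closed set is nowhere dense. Every $\Phi$ outside $\bigcup_n\partial\,\mathrm{pr}(C_n)$ has the required property. ∎

**Theorem 6.** *For generic $\Phi$, every triple satisfies $(P_j)$ for all $j$.*

*Proof.* Fix $d$ and $j\ge1$. Let $\mathcal B\subset Z_d$ be the set where $(P_{j-1})$ holds and $(P_j)$ fails. By (2), the kernels vary continuously on $Z_d$. So each Petri condition is open there, and $\mathcal B$ is locally closed.

We show that no point $z=(\Phi,t_0,v_0)\in\mathcal B$ is persistent. Lemma 5 and induction on $j$ then finish the proof.

Perform the reduction of §2.3 at $z$. Let $S$ be the unit sphere of $E_j$, and put $\ell=k+\dim E_j$. By Proposition 4 and compactness of $S$, there are finitely many elementary fields of degree one on whose span $\Lambda_\beta$ has rank at least $\ell$ for every $\beta\in S$.

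Since $Y^*$ is dense, we can also choose finitely many elementary fields of degree zero which span the cokernel of $D$ on $Y$. Let $\Phi_b$, $b\in\mathbb R^n$, be the extension given by Lemma 2 for all these fields. By the implicit function theorem, the solutions $(t,b,v)$ on $Y$ near $(t_0,0,v_0)$ form a manifold $\mathcal W$ of dimension $k+n$.

Each point of $\mathcal W$ determines a metric on $N\cong\nu$. Identify it with the metric at $z$ by the positive symmetric isometry. This identifies all the corresponding manifolds $\mathcal V$. Replacing each factor in (4) by its hat now defines a smooth map
$$\Xi:\mathcal W\times S\to C^0(\mathcal V).$$
Every point of $\mathcal B$ near $z$ lying over some $\Phi_b$ gives a zero of $\Xi$, because the hats are isomorphisms onto the kernels there.

Consider the direction in $b$ associated with a field $A$ of degree one, with $\dot t=0$ and $\dot v=0$. By Lemma 2, it has $\dot F=0$ and $\dot L=A$, and the normal metric has zero derivative. In particular it is tangent to $\mathcal W$. Differentiating (2) gives
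$$\dot{\hat u}=-QAu,\qquad \dot{\hat w}=-Q^*A^{\mathsf T}w .$$
So the derivative of $\Xi$ in this direction is $-\Lambda_\beta(A)$.

After shrinking $\mathcal W$, the differential of $\Xi$ therefore has rank at least $\ell$ everywhere. Near any point, some $\ell$ linear functionals of $\Xi$ form a submersion. Hence $\Xi^{-1}(0)$ is covered by countably many submanifolds of dimension
$$(k+n)+(\dim E_j-1)-\ell=n-1 .$$
Its projection to $\mathbb R^n$ has measure zero. So for almost every small $b$, a fixed neighbourhood of $z$ contains no point of $\mathcal B$ over $\Phi_b$. Thus $z$ is not persistent. ∎

*Proof of Theorem A.* Cover each $Z_d$ by countably many relatively open sets $O$, on each of which one reduction supplies Kuranishi models $\kappa_z$.

Fix $O$ and a prescribed $\Sigma\subset\mathcal J^r(R)$. Let $\mathcal B$ be the set of $z=(\Phi,t,v)\in O$ such that $j^r\kappa_z(t,0)\in\Sigma$ and transversality fails at $(t,0)$. This set is locally closed.

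Let $\Phi$ satisfy the conclusions of Theorem 6 and of Lemma 5 for $\mathcal B$. Suppose $z=(\Phi,t_0,v_0)\in\mathcal B$. By Proposition 3 there is an extension $\Phi_b$ for which
$$(t,a,b)\mapsto j^r\kappa_{z,b}(t,a)\in\mathcal J^r(R)$$
is a submersion near $(t_0,0,0)$. Here $\kappa_{z,b}$ is defined by the same formula as $\kappa_z$, with $\Phi_b$ in place of $\Phi$.

By Sard's theorem, for almost every small $b$ the map $j^r\kappa_{z,b}$ is transverse to $\Sigma$ on a fixed neighbourhood of $(t_0,0)$. The models at points of $O$ near $z$ over $\Phi_b$ are translates of $\kappa_{z,b}$ by small elements of $R^G$. So none of these points lies in $\mathcal B$. This contradicts the persistence of $z$.

Thus $\mathcal B$ has no points over a generic $\Phi$. There are only countably many choices of chart, cover, $d$, $O$ and $\Sigma$, so the theorem follows. ∎

## 6. Proof of Corollary B

Apply Theorem A to all the submanifolds specified below.

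**(1)** Prescribe $\Sigma=\{0\}\subset\mathcal J^1(R)$. By Schur's lemma, $c(R)$ is the dimension of the space of equivariant endomorphisms of $R$, required to be symmetric in case (d). So
$$\dim\mathcal J^1(R)=\dim R^G+c(R).$$
Since $j^1\kappa(t_0,0)=0$, the map $j^1\kappa=(\kappa,\partial_a\kappa)$ is a submersion at that point.

The zeros of its first component in $T\times R^G$ are the nearby associative graphs over $Y$. They form a $k$-manifold, which is a neighbourhood in $\mathcal M$ because a simple immersion has no automorphisms. The kernel on the cover is isomorphic to $R$ exactly where the second component also vanishes. This locus has codimension $c(R)$.

**(2)** By (1), $R=0$ for every triple. By Lemma 1, every associative is covered by a Galois cover of a simple one. Pullback is injective on $\ker D$.

**(3)** By passing to a Galois cover again, it suffices to show that $0$ is an isolated zero of $\kappa(t_0,\cdot)$ when $R\ne0$. We adapt Tougeron's argument [To] to the equivariant setting.

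Let $\mathfrak m$ be the maximal ideal in the ring $\mathcal O$ of smooth function germs at $0\in R$. Write $(p)$ for the ideal generated by the components of $p$. Consider the real algebraic set
$$\Delta_r=\{p\in\mathcal J^r(R):\dim\mathcal O/((p)+\mathfrak m^{r+1})>r\}.$$
If $p\notin\Delta_r$, two consecutive ideals $(p)+\mathfrak m^i$, $0\le i\le r+1$, coincide. By Nakayama's lemma, any germ with $r$-jet $p$ generates an ideal which contains $\mathfrak m^r$ and has codimension at most $r$. Such a germ has no zeros near $0$ except possibly $0$. It also follows that $\Delta_{r'}$ lies in the preimage of $\Delta_r$ for $r'>r$.

We claim that every $p\in\mathcal J^r(R)$ has an extension outside $\Delta_{r'}$ for all large $r'$. The invariant forms $\prod_{g\in G}(\lambda\circ g)^s$, with $\lambda$ complex linear, have no common zero in $R_{\mathbb C}\setminus\{0\}$. By Bertini's theorem, a general invariant form $h$ of degree $s|G|$ has $\nabla h\neq0$ on $R_{\mathbb C}\setminus\{0\}$. We may take $h$ real, since real forms are Zariski dense. Choose $s|G|>r+1$. Then the complex zero set of $p+\nabla h$ is bounded, hence finite. So its local algebra at $0$ is finite-dimensional, which proves the claim.

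The preimage in $\mathcal J^{r'}(R)$ of an irreducible component of $\Delta_r$ is irreducible. By the claim, it is not contained in $\Delta_{r'}$ for large $r'$. Hence $\operatorname{codim}\Delta_r\to\infty$.

Choose $r$ with $\operatorname{codim}\Delta_r>k+\dim R^G$, and prescribe the strata of $\Delta_r$. Transversality then forces $j^r\kappa(t_0,0)\notin\Delta_r$, so the zero is isolated.

**(4)** By (1), $c(R)=1$. This gives the assertions about the type of $R$.

If $R$ is trivial, then $(\kappa,\partial_a\kappa)$ is a submersion of a plane to a plane, and $\partial_a\kappa(t_0,0)=0$. Hence $\partial_t\kappa\ne0$ and $\partial_a^2\kappa\ne0$ at $(t_0,0)$.

If $R$ is nontrivial, then $R^G=0$ and $\mathcal J^1(R)=\mathbb R\,\mathrm{id}$. The submersion property says that $\mu'(t_0)\ne0$. If also $\dim R=1$, then $\kappa$ is odd in $a$. Prescribing $\{0\}$ in the two-dimensional space $\mathcal J^3(R)$ forces the cubic coefficient to be nonzero.

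Finally, suppose $g\ne1$ acts trivially on $R$. By equivariance of (3), every nearby associative graph is $g$-invariant, so none is simple.

**(5)** For $G=1$, the space $\mathcal J^6(R)$ is the space of 7-jets of functions modulo constants. We use the Thom–Mather classification [TZ]. The jets with a critical point at $0$ decompose into:

* the finitely many orbits, under coordinate changes, of singularities of types $A$, $D$, $E$ with Milnor number at most 6;
* finitely many submanifolds of codimension at least $\dim R+6$.

Moreover, an unfolding of one of these singularities is versal if its jet map is transverse to the orbit. Prescribe all these submanifolds. Those of the second kind are avoided because $k\le5$. Type $A_1$ is excluded because the Hessian vanishes on $R\neq0$. ∎

## 7. The walls occur

**Proposition 7.** *Let $\iota$ be an embedded associative of a coclosed structure $\psi$. Let $\pi$ be a connected Galois cover with finite group $G$, and let $V$ be a nontrivial irreducible real representation of $G$. Then there is a nonempty open set of paths of coclosed structures in $[\psi]$, each of which has a triple with cover $\pi$ and kernel $V$.*

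*Proof.* For a symmetric endomorphism field $A$ of $\nu$, put
$$\psi_A=\psi-d\big(\chi(|y|/\varepsilon)\,\tfrac12\langle Ay,y\rangle\,\mathrm{vol}_Y\big),$$
where $\chi$ is a cutoff equal to 1 near 0. The correction is $O(\varepsilon)$ in $C^0$, so $\psi_A$ is a coclosed $G_2$-structure for small $\varepsilon$. As in Lemma 2, $\iota$ remains associative and its operator becomes $D+A$.

The representation $V$ occurs in $L^2(\tilde Y,\nu)$, hence in an eigenspace of $D$. So there are fields $A$ for which $K=\ker(D+A)$ contains $V$. Choose one with $\dim K$ minimal.

Suppose $K\ne V$. For $A'$ near $A$, the sum $K_{A'}$ of the eigenspaces of $D+A'$ with eigenvalues near zero is isomorphic to $K$. It must be a single eigenspace. Otherwise, subtracting an eigenvalue whose eigenspace contains $V$ would contradict minimality.

By first-order perturbation theory, for every symmetric field $B$ on $Y$ the form $\int\langle Bu,w\rangle$ on $K_{A'}$ is then a multiple of the inner product. So $\varpi_1$ vanishes on all invariant trace-free elements of $S^2K_{A'}$.

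Since $K$ is reducible, $S^2K$ contains such an element $\beta\ne0$. Transport $\beta$ to $K_{A+sB}$ by the isometric part of the spectral projection. This isometry is equivariant, and its derivative at $s=0$ is $u\mapsto-QBu$, where $Q$ is the Green operator of $D+A$. Differentiating gives $\Lambda_\beta(B)=0$ for all $B$. This contradicts Proposition 4 with $j=1$. Hence $K=V$.

Along the path $\psi_{A+t\,\mathrm{id}}$, with $|t|$ small, we have $V^G=0$ and $j^1\kappa(t,0)=t\,\mathrm{id}$. This is a transverse zero in $\mathcal J^1(V)=\mathbb R\,\mathrm{id}$, so it persists for all nearby paths. ∎
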